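\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{notation}{Notation}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\K}{\mathbf{K}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\PGL}{PGL}

\title{Betti numbers of theta intersections\\ and mixing of all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We bound the Betti numbers of a fibre product of $k$ symmetric powers of a curve over its Jacobian. The bound is exponential in the genus and holds for every curve, every $k$ and every characteristic. Shende--Tsimerman and Sawin treated two factors on a hyperelliptic curve. We use the bound to prove the mixing conjecture of Michel and Venkatesh over $\F_q(t)$ for any number $k$ of shifts, when $q$ is odd and large in terms of $k$.
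\end{abstract}

\section{Introduction}

\begin{notation}
A curve is smooth, projective and geometrically connected, $g$ is its genus and $J=\Pic^0$ its Jacobian. Line bundles are usually written additively. For a variety $V$, let $b(V)$ be the sum of the dimensions of the geometric cohomology groups $H^i_c(V,\Q_\ell)$, with $\ell$ different from the characteristic. We write $c_0$ for an absolute constant and $c_k$ for a constant depending only on $k$. Both may change from line to line.

A hyperelliptic curve $C$ has $g\geqslant2$, a map $\pi\colon C\to\P^1$ of degree $2$, and an involution $\iota$. Put $\kappa=\pi^*\O(1)$ and write $\equiv$ for equality in $\Pic C/\Z\kappa$. If $\pi_*L\cong\O(a)\oplus\O(a')$ then $\nu(L):=|a-a'|$. Let $\|L\|$ be the least degree of an effective divisor $D\equiv L$.
\end{notation}

The mixing conjecture of Michel and Venkatesh \cite{MV} predicts that a CM point and its translate by an ideal class become independent when the least norm of an ideal in that class tends to infinity. Over $\Q$, shifts of small norm were treated in \cite{EMV}. Khayutin \cite{Kh} treated any number of shifts, assuming splitting conditions and the absence of exceptional zeros.

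Over $\F_q(t)$ the CM points are the bundles $\pi_*L$. Shende and Tsimerman \cite{ST} reduced the conjecture for pairs, with $q$ large, to an exponential bound for the Betti numbers of the intersection of two translated theta loci in a hyperelliptic Jacobian. They proved such a bound in characteristic $0$. Sawin \cite{Sawin} proved it in characteristic $p$ by means of characteristic cycles, and so obtained mixing for pairs. To our knowledge, neither the bound nor mixing was known for three or more translates, and the bound was not known for arbitrary curves. Our goal is to prove these statements.

Let $M_1,\ldots,M_k$ be line bundles of degrees $d_i\geqslant0$ on a curve $X$. Put
\[ Y(M_1,\ldots,M_k)=\Big\{(D_i)\in\prod X^{(d_i)}\ \Big|\ D_1-M_1\sim\cdots\sim D_k-M_k\Big\}. \]
It maps onto the intersection of the translated theta loci $W_{d_i}-M_i\subseteq J$.

\begin{theorem}\label{betti}
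Let $X$ be a curve over an algebraically closed field, and let $0\leqslant\deg M_i\leqslant d$ for all $i$. Then
\[ b(Y(M_1,\ldots,M_k))\leqslant c_0^{\,k^4(g+d+1)}. \]
\end{theorem}

\begin{corollary}\label{hyp}
Let $C$ be hyperelliptic. For all $M_i\in\Pic C$ and $n_i\geqslant0$, the sets
\[ \{L\in J\mid \nu(L+M_i)\geqslant n_i,\ 1\leqslant i\leqslant k\},\qquad \{L\in J\mid \nu(L+M_i)=n_i,\ 1\leqslant i\leqslant k\} \]
satisfy $b\leqslant c_k^g$.
\end{corollary}

Weight each $\PGL_2$-bundle on $\P^1_{\F_q}$ by the inverse of its number of automorphisms, and give each parity of $\nu$ total mass $1$. The result is
\[ \mu(0)=1-q^{-1},\qquad \mu(n)=(q^2-1)q^{-n-1}\quad(n\geqslant1). \]

\begin{theorem}\label{mixing}
For each $k\geqslant2$ there is a $q_0(k)$ with the following property. For every odd prime power $q\geqslant q_0(k)$ and every $\epsilon>0$ there is an $R$ such that
\[ \left|\frac{\#\{L\in J(\F_q)\mid\nu(L+M_i)=n_i,\ 1\leqslant i\leqslant k\}}{\#J(\F_q)}-\prod_{i=1}^k\mu(n_i)\right|<\epsilon \]
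whenever $C/\F_q$ is hyperelliptic, $M_1,\ldots,M_k\in\Pic C$ satisfy $\|M_i-M_j\|\geqslant R$ for $i\neq j$, and each $n_i\geqslant0$ has the parity of $\deg M_i+g+1$.
\end{theorem}

We group the shifts into clusters that are far from each other. There are then three things to do:
\begin{itemize}
\item Task 1: Bound the Betti numbers, by passing to a variety cut out by $O(g)$ quadrics in $O(g)$ variables (Section~\ref{sec:betti}).
\item Task 2: Show that distant clusters are transversal outside a set of codimension proportional to $g$, and hence independent (Sections~\ref{sec:trans} and~\ref{sec:indep}).
\item Task 3: Treat a single cluster with automorphic forms (Sections~\ref{sec:fourier} and~\ref{sec:hecke}).
\end{itemize}

\begin{remark}
The field $\F_q$ is fixed while the genus grows, and no splitting condition is imposed. We do not treat small $q$, and for $k=2$ our constants are much worse than those of \cite{Sawin}.
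\end{remark}

\section{Upper bound for the Betti numbers}\label{sec:betti}

In this section the ground field is algebraically closed. By \cite[Theorem 12]{Katz}, if $V\subseteq\A^n$ is defined by $r$ equations of degree at most $\delta$, then
\begin{equation}\label{katz}
b(V)\leqslant3(\delta+2)^{n+r}.
\end{equation}
This is stated over finite fields, and the general case follows by spreading out. We also use the following standard facts.
\begin{enumerate}
\item[(a)] If $Z\subseteq V$ is closed, each of $b(V)$, $b(Z)$, $b(V-Z)$ is at most the sum of the other two. For several closed subsets, $b(V-\bigcup Z_i)\leqslant\sum_I b(\bigcap_{i\in I}Z_i)$, where $I=\emptyset$ gives $V$.
\item[(b)] Finite bijective morphisms and torsors under vector bundles preserve $b$.
\item[(c)] If $P\to V$ is a $\mathbb G_m$-torsor then $b(V)\leqslant(\dim V+1)\,b(P)$. This follows from the exact sequence $H^{i-2}_c(V)\to H^i_c(V)\to H^{i+1}_c(P)$.
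\end{enumerate}

\subsection{Line subbundles}

The construction below is a variant of Jouanolou's device \cite{Jou}, which replaces a line by the projectors onto it.

\begin{prop}\label{sub}
Let $E=M_1\oplus\cdots\oplus M_k$ with $0\leqslant\deg M_i\leqslant d$. For $j\geqslant0$ let $S_j(E)$ be the variety of line subbundles of $E$ of degree $j$. Then
\[ b(S_j(E))\leqslant3\cdot4^{12k^4(g+d+1)}. \]
\end{prop}

\begin{proof}
Choose a line bundle $H$ of degree $2d+2g$ and sections $\sigma_1,\sigma_2$ of $H$ without common zero. Let $\mathcal U$ be the reduced variety of pairs $u_1,u_2\in H^0(\End E\otimes H)$ such that $\tr u_a=\sigma_a$ and such that
\[ u=(u_1,u_2)\colon E\oplus E\to E\otimes H \]
satisfies $\wedge^2u=0$. The trace conditions define an affine space of dimension at most $2k^2(3d+2g+1)$. There are at most $k^4$ minors, each a section of a line bundle of degree at most $6d+4g$. So $\wedge^2u=0$ amounts to at most $k^4(6d+4g+1)$ quadratic equations. By~(\ref{katz}), $\mathcal U$ satisfies the stated bound.

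Since the traces have no common zero, $u$ has rank exactly $1$ at every point of $\mathcal U\times X$. Its image is therefore a family of line subbundles $\Lambda\otimes H$. The degree of $\Lambda$ is locally constant, so the part $\mathcal U_j$ where it equals $j$ is open and closed. In particular $b(\mathcal U_j)\leqslant b(\mathcal U)$.

The fibre of $\mathcal U_j\to S_j(E)$ over $\Lambda$ consists of the lifts of $\sigma_1,\sigma_2$ in
\[ 0\to(E/\Lambda)^\vee\otimes\Lambda\otimes H\to E^\vee\otimes\Lambda\otimes H\to H\to0. \]
The $H^1$ of the left term is dual to ${\rm Hom}(\Lambda\otimes H\otimes K_X^{-1},E/\Lambda)$. The source has degree greater than $2d$. Line subbundles of $E/\Lambda$ have degree at most $2d-j$, because subbundles of rank $2$ of $E$ have degree at most $2d$. Hence this $H^1$ vanishes. By cohomology and base change, $\mathcal U_j\to S_j(E)$ is a torsor under a vector bundle, and (b) applies.
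\end{proof}

\begin{proof}[Proof of Theorem~\ref{betti}]
Stratify $Y(M_1,\ldots,M_k)$ by the degree $j\leqslant d$ of the greatest common divisor of the $D_i$. Up to a finite bijection the stratum is $X^{(j)}\times Y_j$. Here $Y_j$ consists of the tuples of effective divisors $D_i$ of degree $d_i-j$ that have no common point and for which all $D_i-M_i$ are equivalent. We have $b(X^{(j)})\leqslant(j+1)4^g$, since the cohomology of $X^{(j)}$ is the invariant part of that of $X^j$.

Let $S_j^\circ\subseteq S_j(E)$ be the set of $\Lambda$ for which all projections $\Lambda\to M_i$ are non-zero. Taking their zero divisors makes $S_j^\circ$ a $\mathbb G_m^{k-1}$-torsor over $Y_j$. By (c) and (a),
\[ b(Y_j)\leqslant(kd+k)^{k-1}\sum_{\emptyset\neq I\subseteq\{1,\ldots,k\}}b\Big(S_j\Big(\bigoplus_{i\in I}M_i\Big)\Big). \]
Now apply Proposition~\ref{sub}.
\end{proof}

\subsection{Hyperelliptic curves}

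\begin{definition}
An effective divisor on $C$ is \emph{primitive} if it contains no geometric fibre $\pi^*(x)$.
\end{definition}

Every effective divisor is uniquely a primitive one plus a pull-back. Since $\deg\pi_*L=\deg L-g-1$, we have
\[ \|L\|=g+1-\nu(L). \]
The function $\|\cdot\|$ is subadditive, and $\|-L\|=\|L\|$ because $-D\equiv\iota D$. A primitive $D$ of degree $d\leqslant g$ gives a nowhere vanishing section of $\pi_*\O(D)$. So $\pi_*\O(D)\cong\O\oplus\O(d-g-1)$ and $h^0(D)=1$.

Let $1\leqslant n\leqslant g+1$ have the parity of $\deg M+g+1$. It follows that $\{L\in J\mid\nu(L+M)\geqslant n\}$ is a translate of $W_{g+1-n}$, and that $\{\nu(L+M)=n\}$ is isomorphic to the smooth variety of primitive divisors of degree $g+1-n$. Both have codimension $n-1$.

\begin{proof}[Proof of Corollary~\ref{hyp}]
Let $\mathbf d=(d_i)$, where $0\leqslant d_i\leqslant g$ has the parity of $\deg M_i$. Twist $M_i$ by $\kappa$ so that it has degree $d_i$. Let $\beta(\mathbf d)$ be the value of $b$ on the part of $Y(M_1,\ldots,M_k)$ where all $D_i$ are primitive. Stratifying by the number $r_i$ of fibres in $D_i$ gives
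\[ \beta(\mathbf d)\leqslant B+\sum_{\mathbf r\neq0}\beta(\mathbf d-2\mathbf r)\prod_i(r_i+1), \]
where $B$ is the bound of Theorem~\ref{betti} with $d=g$. We have
\[ \sum_{\mathbf r\neq0}\prod_i(r_i+1)(4k)^{-2r_i}=(1-(4k)^{-2})^{-2k}-1\leqslant\tfrac12, \]
so induction gives $\beta(\mathbf d)\leqslant B(4k)^{\sum d_i}$.

In the first set of the corollary, discard the indices with $n_i=0$. If none remain, the set is $J$ and $b(J)=4^g$. Otherwise it is a union of at most $(g+1)^k$ strata of the kind just bounded. The second set follows from the first by (a).
\end{proof}

\section{Transversality of distant shifts}\label{sec:trans}

In this section $C$ is hyperelliptic over an algebraically closed field of odd characteristic. Write it as $y^2=f$ with $f\in H^0(\P^1,\O(2g+2))$. On $E=\pi_*L$, multiplication by $y$ is a traceless map $E\to E(g+1)$, which we also call $y$. We write $\End_0$ for traceless endomorphisms.

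Fix $0\leqslant m\leqslant g$ and put $e=g+1+m$. Fix $M_1,\ldots,M_s$, with $s\geqslant2$ and $\|M_i-M_j\|\geqslant\Delta$ for $i\neq j$.

\begin{definition}
Let $B_m\subseteq J$ be the closed set of those $L$ for which there are $\theta_i\in H^0(\End_0(\pi_*(L+M_i))(m))$, not all zero, with $\sum_i\tr(\theta_iy)=0$ in $H^0(\P^1,\O(e))$.
\end{definition}

\begin{prop}\label{codim}
The codimension of $B_m$ is at least $\Delta/(6^ss!)-4s(m+1)$.
\end{prop}

\noindent{\bf Overview of the proof of Proposition~\ref{codim}:}\\[2pt]
Section~\ref{sec:nil} treats relations with nilpotent $\theta_i$ by induction on the number of terms. The inductive step moves $L$ deep into one theta locus while it stays shallow in the others. Section~\ref{sec:gen} reduces the general case to the nilpotent one.

\subsection{The nilpotent case}\label{sec:nil}

Let $\mathcal N(L)$ be the cone of those $\omega\in H^0(\P^1,\O(e))$ that vanish on $\pi_*D$ for some effective $D\equiv L$ of degree at most $e$. The condition $\omega\in\mathcal N(L+M_i)$ is closed in $(L,\omega)$, because symmetric powers are projective.

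\begin{lemma}\label{cone}
\begin{enumerate}
\item If $\theta\in H^0(\End_0(\pi_*L)(m))$ is non-zero and $\det\theta=0$, then $\tr(\theta y)$ is a non-zero element of $\mathcal N(L)$.
\item $\dim\mathcal N(L)\leqslant2m+2\nu(L)+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The kernel of $\theta$ is a line subbundle. After twisting $L$ by $\kappa$, it is generated by a section $z$ of $L$, with divisor $D$ say. Then $\theta(w)=p\,(z\wedge w)\,z$ for a non-zero form $p$, so $\tr(\theta y)=p\,(z\wedge yz)$. The factor $z\wedge yz$ is the determinant of $z\colon\pi_*\O_C\to\pi_*L$, and its divisor is $\pi_*D$.

2. Let $D\equiv L$ be effective of degree $d\leqslant e$. The larger summand of $\pi_*\O(D)$ has degree at most $(m+\nu)/2$, so $\dim|D|\leqslant m+\nu+1$. Since $d\geqslant g+1-\nu$, the forms that vanish on $\pi_*D$ form a space of dimension at most $m+\nu+1$.
\end{proof}

For $I\subseteq\{1,\ldots,s\}$, let $Z_I\subseteq J$ be the closed set of those $L$ for which there are $\omega_i\in\mathcal N(L+M_i)$, $i\in I$, not all zero, with sum $0$. It grows with $I$. Let $z_j$ be the minimum of $g$ and the codimensions of the $Z_I$ with $\#I=j$. We abbreviate $\nu_i=\nu(L+M_i)$.

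\begin{lemma}\label{two}
\begin{enumerate}
\item $z_2\geqslant\Delta/6-m-1$.
\item Let $W\not\subseteq Z_{\{i,j\}}$ be irreducible, and let $\nu_i,\nu_j$ be the generic values on $W$. Then $\dim W\leqslant g+2-\nu_i-\nu_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $W$ be a component of $Z_{\{1,2\}}$ of codimension $c$. At a general $L\in W$ we have $\nu_1,\nu_2\leqslant c+1$. There are $\omega\neq0$ and effective $D_i\equiv L+M_i$ with $\pi_*D_i\leqslant\Div\omega$, and $\deg D_i\geqslant g-c$. Match the points of $D_1$ and $D_2$ above the common part of $\pi_*D_1$ and $\pi_*D_2$. This gives effective divisors with
\[ D_1=D+H+R_1,\qquad D_2=D+\iota H+R_2,\qquad\deg R_i\leqslant m+c+1. \]
Then $M_1-M_2\equiv2H+R_1+\iota R_2$, so $\deg H\geqslant\Delta/2-(m+c+1)$. Given $R_1,R_2$ and $\deg H$, there are finitely many choices for the class of $H$. So $D,R_1,R_2$ determine $L$ up to finitely many choices. For some choice of the degrees we get
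\[ g-c\leqslant e-\deg H+\deg R_2\leqslant g+1+m-\Delta/2+2(m+c+1), \]
which is the claim.

2. Identify $H^0(K_C)$ with $H^0(\P^1,\O(g-1))$. The conormal space to the stratum of $\nu_i\geqslant1$ at a primitive divisor $D$ is $H^0(K_C-D)$, the space of forms that vanish on $\pi_*D$. Multiplication by a fixed non-zero form of degree $m+2$ embeds it in $\mathcal N(L+M_i)$. The stratum $\nu_i=0$ is open. So the two strata are transversal at every $L\notin Z_{\{i,j\}}$.
\end{proof}

\begin{lemma}\label{step}
For $3\leqslant j\leqslant s$ we have $z_{j-1}\leqslant5j(z_j+m+2)$.
\end{lemma}

\begin{proof}
We may assume that $Z_I$, with $I=\{1,\ldots,j\}$, has a component $W$ of codimension $c=z_j$. Let $n$ be $4j(m+c+2)$ or this number plus $1$, whichever has the parity of $\nu_1$. We suppose $c+n\leqslant z_{j-1}$ and derive a contradiction.

For $d\leqslant e$ consider the projective variety of all $(L,D,[\omega_1:\cdots:\omega_j])$ with
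\[ D\in C^{(d)},\quad D\equiv L+M_1,\quad\omega_1|_{\pi_*D}=0,\quad\omega_i\in\mathcal N(L+M_i),\quad\textstyle\sum\omega_i=0. \]
For some $d$ it contains an irreducible closed $T$ that maps onto $W$.

By Poincar\'e's formula, the class of $\{\nu_1\geqslant n\}$ is a positive multiple of $\Theta^{n-1}$. So this locus meets $W$. Let $W'$ be a component of the intersection. Then
\begin{equation}\label{dimW}
g-c-n+1\leqslant\dim W'\leqslant g-n+1.
\end{equation}
A general $L\in W'$ therefore lies in no $Z_{I'}$ with $I'\subsetneq I$. Lemma~\ref{two} and~(\ref{dimW}) give $\nu_i\leqslant c+1$ there, for $2\leqslant i\leqslant j$.

If $D\in C^{(d)}$ has $\nu(D)\geqslant n>m$, then one summand of $\pi_*\O(D)$ is negative. So the locus $\nu(D)\geqslant n$ consists of the divisors that contain $r=\max(0,(d-g-1+n)/2)$ fibres. It has codimension $r\leqslant(m+n)/2$ in the smooth variety $C^{(d)}$. Let $T'$ be a component of its preimage in $T$ that maps onto $W'$. Then
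\[ \dim T'\geqslant g-c-(m+n)/2. \]

Over a general $L\in W'$ we have $\omega_1\neq0$, since there is no shorter relation. So $\omega_2,\ldots,\omega_j$ determine $\omega_1$, and they determine $D$ up to finitely many choices. By Lemma~\ref{cone} and~(\ref{dimW}),
\[ \dim T'\leqslant g-n+(j-1)(2m+2c+4). \]
The two bounds give $n<4j(m+c+2)$, a contradiction.
\end{proof}

Lemma~\ref{step} implies $z_{j-1}+m+2\leqslant6j(z_j+m+2)$. With Lemma~\ref{two} we find
\begin{equation}\label{zs}
z_s\geqslant\Delta/(6^ss!)-m-2.
\end{equation}

\subsection{The general case}\label{sec:gen}

\begin{lemma}\label{finite}
Let $0\neq\theta\in H^0(\End_0(\pi_*L)(m))$. Then $\deg L$, $\omega=\tr(\theta y)$ and $\det\theta$ determine $L$ up to finitely many choices.
\end{lemma}

\begin{proof}
Put $\gamma=\theta y-y\theta$. If $\gamma=0$, then $\theta$ is multiplication by a traceless section of $m\kappa$. That is impossible for $m\leqslant g$. So $\gamma\neq0$. Since $\gamma y=-y\gamma$, it comes from a non-zero map $\iota^*L\to L+e\kappa$. The zero divisor of this map lies above the divisor of $-\det\gamma=\omega^2+4f\det\theta$. So there are finitely many choices for $L-\iota^*L=2L-(\deg L)\kappa$.
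\end{proof}

\begin{proof}[Proof of Proposition~\ref{codim}]
By~(\ref{zs}) it suffices to show $\dim B_m\leqslant g-z_s+s(2m+1)$. Suppose not. Cutting $B_m$ with $g-z_s+1$ general hypersurfaces gives a closed $W$ of dimension at least $s(2m+1)$ that is disjoint from $Z_{\{1,\ldots,s\}}$.

The relations $(L,[\theta_1:\cdots:\theta_s])$ with $L\in W$ form a projective variety that maps onto $W$. Map it to a weighted projective space, by the coefficients of all $\tr(\theta_iy)$ in weight $1$ and of all $\det\theta_i$ in weight $2$. By Lemma~\ref{cone} this is a morphism. By Lemma~\ref{finite} each fibre has finite image in $J$. So the image has dimension at least $s(2m+1)$, and it contains a point where the $s(2m+1)$ coefficients of the determinants vanish. Lemma~\ref{cone} puts the corresponding $L$ in $Z_{\{1,\ldots,s\}}$, a contradiction.
\end{proof}

\section{Clusters of shifts}

From now on $C$ is hyperelliptic over $\F_q$ with $q\geqslant5$ odd. Note that $\#J(\F_q)\geqslant(\sqrt q-1)^{2g}\geqslant4^{-g}q^g$.

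\begin{definition}
A \emph{cluster} consists of $M\in\Pic C$, a primitive divisor $A$, divisors $0\leqslant A_i\leqslant A$, all defined over $\F_q$, and integers $n_i\geqslant0$ with the parity of $\deg(M-A_i)+g+1$. Its \emph{centre} is $M$, its \emph{members} are the $M-A_i$, and its \emph{level} is $\deg A$. Its \emph{locus} is
\[ V=\{L\in J\mid\nu(L+M-A_i)=n_i\text{ for all }i\}. \]
For a character $\chi$ of $J(\F_q)$ put $\widehat V(\chi)=\sum_{L\in V(\F_q)}\chi(L)/\#J(\F_q)$.
\end{definition}

Put $N=\pi_*A$. As $A$ is primitive, $\pi$ maps it isomorphically onto $N$. Let $\mathcal B_N$ be the smooth stack of pairs $E'\subseteq E$ of rank $2$ bundles on $\P^1$ with $E/E'\cong\O_N$. We have a map
\begin{equation}\label{toB}
J\to\mathcal B_N,\qquad L\mapsto\big(\pi_*(L+M-A)\subseteq\pi_*(L+M)\big).
\end{equation}
Each $\pi_*(L+M-A_i)$ equals $E'+E(-\pi_*A_i)$. So $V$ is the preimage of a locally closed substack of $\mathcal B_N$.

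\subsection{Distant clusters are independent}\label{sec:indep}

\begin{prop}\label{indep}
Take $s\geqslant2$ clusters with $k$ members in all, with centres $M^1,\ldots,M^s$ and loci $V_1,\ldots,V_s$. Let $m\leqslant g$ be the sum of their levels. Suppose $g\geqslant4$ and $\|M^a-M^{a'}\|\geqslant\Delta$ for $a\neq a'$, where $\Delta\leqslant g/2$. Put
\[ \gamma=\frac{\Delta}{6^kk!}-4k(m+1),\qquad\eta=\max_a\max_{\chi\neq1}|\widehat V_a(\chi)|. \]
If $q$ is large in terms of $k$, then
\[ \left|\frac{\#(V_1\cap\cdots\cap V_s)(\F_q)}{\#J(\F_q)}-\prod_a\widehat V_a(1)\right|\leqslant c_k^g\,(\eta+q^{1-\gamma/2}). \]
\end{prop}

\begin{proof}
Let $S=J^s$. Let $\mathcal F$ be the extension by zero to $J\times S$ of the constant sheaf on $\{(L,t)\mid L+t_a\in V_a\text{ for all }a\}$, and let $p\colon J\times S\to S$ be the projection. Let $U\subseteq S$ be the open set where the $M^a+t_a$ are at mutual distance at least $\Delta$. It contains $0$, and its complement has codimension at least $2$.

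\emph{Step 1: $\mathcal F$ is universally locally acyclic over $S$ at $(L,t)$ if $L$ is outside the set $B_m$ attached to the $M^a+t_a$.} The sheaf is pulled back from $\prod\mathcal B_{N_a}$. So it suffices to show that $J\times S\to\prod\mathcal B_{N_a}\times S$ is smooth at $(L,t)$. This means that
\[ H^1(\P^1,\pi_*\O_C)\to\bigoplus_aH^1(\P^1,\mathcal E_a),\qquad\mathcal E_a=\End E_a\cap\End E_a', \]
is onto. We use Serre duality. Since $\mathcal E_a\supseteq(\End E_a)(-N_a)$, an element of $H^0(\mathcal E_a^\vee\otimes\Omega^1)$ is an $\End E_a$-valued $1$-form $\theta_a$ with poles bounded by $N_a$. It is traceless, because $1\in\mathcal E_a$ and $H^0(\P^1,\Omega^1)=0$. An element of the kernel of the dual map satisfies $\sum\tr(\theta_ay)=0$. After clearing the poles, a non-zero such element would put $L$ in $B_m$.

\emph{Step 2: $R^ip_*\mathcal F$ is lisse on $U$ for $i>2g-\gamma+1$.} We argue as in Katz's appendix to \cite{Hooley}. Pull back to a strictly henselian trait over $U$. By Step 1 and Proposition~\ref{codim}, the complex of vanishing cycles has support of dimension at most $g-\gamma$. It lies in perverse degrees at most $g$, because nearby cycles are right $t$-exact \cite[4.4.2]{BBD}. So its hypercohomology vanishes in degrees above $2g-\gamma$. Hence all specialization maps of $R^ip_*\mathcal F$ on $U$ are isomorphisms for $i>2g-\gamma+1$.

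\emph{Step 3: the count involves few characters.} By Corollary~\ref{hyp}, the stalks of $Rp_*\mathcal F$ have total dimension at most $B=c_k^g$. The lisse sheaves of Step 2 extend to $S$ by purity of the branch locus. The geometric fundamental group of $S$ is abelian, and its Frobenius coinvariants are $S(\F_q)$ by Lang's theorem. In the semisimplification of a lisse sheaf, only the geometric characters fixed by Frobenius contribute to traces at rational points. So the trace function of a lisse sheaf of rank $r$ is a linear combination of at most $r$ characters of $S(\F_q)$.

Let $\Phi(t)$ be the proportion of $L\in J(\F_q)$ with $L+t_a\in V_a$ for all $a$. We apply the trace formula, and Deligne's bound \cite{Weil2} in degrees $i\leqslant2g-\gamma+1$. This gives a combination $\Psi$ of at most $B$ characters with
\[ |\Phi(t)-\Psi(t)|\leqslant\epsilon_1:=4^gBq^{1-\gamma/2}\qquad\text{for all }t\in U(\F_q). \]

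\emph{Step 4: comparison with the average.} The mean of $\Phi$ on $S(\F_q)$ is $\alpha=\prod\widehat V_a(1)$. Its Fourier coefficients are the products $\prod\widehat V_a(\chi_a)$ with $\prod\chi_a=1$. In a non-trivial term some $\chi_a$ is not $1$, and it is determined by the others. So Parseval gives $\|\Phi-\alpha\|_2^2\leqslant s\eta^2$, with respect to the uniform probability measure.

There are at most $2^{j+1}q^j$ effective divisors of degree $j$ on $C$. So the complement of $U(\F_q)$ has density $\lambda\leqslant c_k^gq^{-g/2}$, and $\lambda(B+1)\leqslant\frac12$ if $q$ is large. Since $\Psi-\alpha$ involves at most $B+1$ characters,
\[ \|\Psi-\alpha\|_\infty^2\leqslant(B+1)\|\Psi-\alpha\|_2^2\leqslant(B+1)\big(2s\eta^2+2\epsilon_1^2+\lambda\|\Psi-\alpha\|_\infty^2\big). \]
Hence $\|\Psi-\alpha\|_\infty^2\leqslant4(B+1)(s\eta^2+\epsilon_1^2)$. Now take $t=0$.
\end{proof}

\subsection{The Fourier coefficients of a cluster}\label{sec:fourier}

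This is the usual deduction of equidistribution from bounds for $L$-values, as in \cite{MV}. We can afford to lose a factor $c_0^g$.

Let $F=\F_q(t)$, with adeles $\A$. Let $G=\PGL_2$ and $\K=G(\widehat\O)$. Give $\mathcal X=G(F)\backslash G(\A)$ its invariant probability measure. Then $\mathcal X/\K_0(N)$ is the set of pairs $E'\subseteq E$ as above, up to twist. A cluster defines the compactly supported function
\begin{equation}\label{phi}
\phi(x)=\prod_i\phi_i(xa_i)
\end{equation}
on $\mathcal X/\K_0(N)$. Here $\phi_i$ is the $\K$-invariant indicator function of $\nu=n_i$, and $a_i$ is the diagonal element that corresponds to the divisor $N_i=\pi_*A_i$. The parity of $\deg E$ divides $\mathcal X$ into two halves. The function $\phi$ is supported on one of them, which we call $\mathcal X^+$ and give its own probability measure.

\begin{prop}\label{fourier}
For a cluster of level $m\leqslant g$, the numbers $|\widehat V(\chi)|$ with $\chi\neq1$, and $|\widehat V(1)-\int_{\mathcal X^+}\phi\,|$, are $O_q(c_0^g\,q^{2m-g/2})$.
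\end{prop}

\begin{proof}
Let $K=\F_q(C)$ and identify $G$ with $\PGL_F(K)$. Let $T\subset G$ be the torus with $T(F)=K^*/F^*$, and let $T_0\subset T(\A)$ be the image of the integral ideles. Then $\mathcal P=T(F)\backslash T(\A)/T_0$ is $\Pic C/\Z\kappa$, which contains $J(\F_q)$ with index $2$. The map~(\ref{toB}) has the form $t\mapsto tx_0$ for some $x_0\in G(\A)$. Extend $\chi$ to $\mathcal P$ and put
\[ P(\varphi)=\frac1{\#\mathcal P}\sum_{t\in\mathcal P}\chi(t)\varphi(tx_0). \]
Then $\widehat V(\chi)=2P(\phi)$. We use the spectral expansion of $\phi$ \cite{Harder}. The $\K_0(N)$-invariant one-dimensional representations are $1$ and $(-1)^{\deg E}$. They contribute $\int_{\mathcal X^+}\phi$ if $\chi=1$ on $J(\F_q)$, and $0$ otherwise.

Let $\Sigma$ be the set of places that divide $N$ or ramify in $K$, so that $\#\Sigma\leqslant3g+2$. Put $I=[\K:\K_0(N)]\leqslant2^gq^m$. Cuspidal representations are tempered and have pure Galois representations by \cite{Drinfeld}. So by \cite{Weil2}, each complete $L$-function below is a rational function of $q^{-s}$ with $O(g)$ zeros, all on ${\rm Re}\,s=\frac12$, and $O(1)$ poles, all on ${\rm Re}\,s\in\{0,1\}$. It is therefore at most $c_0^g$ in absolute value on ${\rm Re}\,s=\frac12$, and at least $c_0^{-g}$ on ${\rm Re}\,s=1$. The same holds after the Euler factors in $\Sigma$ are removed.

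\emph{Cusp forms.} Let $\varphi$ be a $\K_0(N)$-invariant pure tensor of norm $1$ in a cuspidal representation $\Pi$. Write its translate by $x_0$ as $\otimes\varphi_v$ with unit vectors $\varphi_v$. Waldspurger's formula, proved in odd characteristic in \cite{CW}, reads
\[ |P(\varphi)|^2=\frac{c}{\#\mathcal P}\cdot\frac{\zeta^\Sigma(2)\,L^\Sigma(\frac12,\Pi_K\otimes\chi)}{L^\Sigma(1,\Pi,{\rm Ad})\,L^\Sigma(1,\varepsilon_{K/F})}\prod_{v\in\Sigma}\int_{T(F_v)}\chi_v(t)\langle t\varphi_v,\varphi_v\rangle\,dt. \]
Here $\varepsilon_{K/F}$ is the quadratic character, $T_{0,v}$ has volume $1$, and $c$ depends at most on $q$. At a non-split place the integral is at most $2$. For tempered representations, \cite{CHH} gives
\begin{equation}\label{chh}
|\langle h\xi,\xi'\rangle|\leqslant\big(\dim\langle\K_v\xi\rangle\dim\langle\K_v\xi'\rangle\big)^{1/2}(r+1)\,q_v^{-r/2}\,\|\xi\|\,\|\xi'\|
\end{equation}
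when $h$ moves the vertex of $\K_v$ a distance $r$ in the tree. At a split place the vertex of $x_0$ lies on the apartment of $T$, so the integral is at most $c_0[\K_v:\K_0(N)_v]$. Hence $|P(\varphi)|^2=O_q(c_0^gIq^{-g})$. Cusp forms of level $N$ vanish where $\nu>m$, so they span a space of dimension at most $(m+1)I$.

\emph{Eisenstein series.} Take the Borel subgroup that fixes the line $F\subset K$. Let $\psi$ be a unitary idele class character. Let $\xi$ be a $\K_0(N)$-invariant pure tensor in the representation induced from $\psi$, of norm $1$ on $\K$. Then $|\xi|\leqslant I^{1/2}$ on $\K$. The group $T(F)$ acts simply transitively on $\P^1(F)$ and meets $T_0$ trivially. So, in the sense of analytic continuation in $\psi$,
\[ P({\rm Eis}(\xi))=\frac1{\#\mathcal P}\sum_{t\in T(\A)/T_0}\chi(t)\,\xi(tx_0). \]
After a translation of $t$, the lattices $tx_0\K$ are the $\pi_*\O(D)$ with $D$ primitive, and $|\xi(tx_0)|\leqslant I^{1/2}q^{(g+1-\deg D)/2}$. The sum is an Euler product. The factors outside $\Sigma$ multiply to $L^\Sigma(\frac12,\chi\cdot\psi\circ{\rm Nm})/L^\Sigma(1,\psi^2)$. The rest converges absolutely and is at most $c_0^gI^{1/2}q^{(g+1)/2}$. So again $|P({\rm Eis}(\xi))|^2=O_q(c_0^gIq^{-g})$. The conductor of $\psi$ divides $N$, so the continuous spectrum of level $N$ has total Plancherel mass $O_q(q^mI)$.

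Since $\|\phi\|_2\leqslant1$, the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{The mean of a cluster}\label{sec:hecke}

\begin{prop}\label{hecke}
Fix $q$ and $k$. For clusters with at most $k$ members, at mutual distance at least $R$, the difference $\int_{\mathcal X^+}\phi-\prod\mu(n_i)$ tends to $0$ uniformly as $R\to\infty$.
\end{prop}

\begin{proof}
For one member the difference is $0$. We use induction on the number of members. We have
\[ R\leqslant\|A_1-A_2\|\leqslant\sum_v|\ord_vN_1-\ord_vN_2|\deg v. \]
There are finitely many places of bounded degree, so the largest term tends to infinity with $R$. At that place $v$ there is a gap between two consecutive values $\alpha<\beta$ of the $\ord_vN_i$ whose length $r=\beta-\alpha$ satisfies $q_v^r\to\infty$.

Write~(\ref{phi}) as $\phi=\phi_+\phi_-$, where $\phi_+$ collects the factors with $\ord_vN_i\geqslant\beta$. Both $\phi_+$ and $\phi_-$ are supported on $\mathcal X^+$. Label the standard apartment of the tree at $v$ by $\Z$. For $h\in G(F_v)$, the value $\phi_+(xh)$ depends on $h$ only through the ray $h[\beta,\infty)$, and $\phi_-(xh)$ only through $h(-\infty,\alpha]$.

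The pointwise stabilizer of $[\alpha,\beta]$ is transitive on the pairs of rays that extend this segment. Averaging over it gives
\[ \int_{\mathcal X}\phi=\langle\phi_+',\phi_-'\rangle, \]
where $\phi'_+$ and $\phi'_-$ are the averages of $\phi_+$ and $\phi_-$ over the Iwahori subgroups of the edges $[\beta-1,\beta]$ and $[\alpha,\alpha+1]$.

These functions are invariant under integral diagonal matrices. So their one-dimensional components are unramified, and these contribute $\frac12\int_{\mathcal X^+}\phi_+\int_{\mathcal X^+}\phi_-$. The rest of $L^2(\mathcal X)$ is tempered. If $r\geqslant3$, then by~(\ref{chh}) it contributes at most $(q_v+1)(r+1)q_v^{-r/2}$, which tends to $0$.

If $r\leqslant2$ then $q_v\to\infty$. Averaging $\phi'_+$ and $\phi'_-$ over the full stabilizers of $\beta$ and $\alpha$ changes each by at most $2/(q_v+1)$. After that, (\ref{chh}) gives the bound $(r+1)q_v^{-r/2}$, which tends to $0$.

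In both cases $\int_{\mathcal X^+}\phi=\int_{\mathcal X^+}\phi_+\int_{\mathcal X^+}\phi_-+o(1)$, and the induction hypothesis applies to $\phi_\pm$.
\end{proof}

\section{Mixing of all orders}

We form the clusters at a gap between scales, a device familiar from work on multiple mixing such as \cite{BEG}.

\begin{proof}[Proof of Theorem~\ref{mixing}]
We let $R\to\infty$. Then $g\to\infty$, because $R\leqslant g+1$. Put $\rho=1/(16k^26^kk!)$. There are fewer than $k^2$ distances $\|M_i-M_j\|$. So for some $\Delta=\rho^lg$ with $1\leqslant l\leqslant k^2$, none of them lies in $(\rho\Delta,\Delta]$. Then $\|M_i-M_j\|\leqslant\rho\Delta$ is an equivalence relation.

We turn each equivalence class into a cluster. Pick an index $i_0$ in it, and write $M_i\equiv M_{i_0}+D_i$ with $D_i$ primitive of degree at most $\rho\Delta$ and $D_{i_0}=0$. Choose one place $P$ of $C$ above each split or ramified place of $\P^1$. Using $\iota P\equiv-P$, write $D_i\equiv\sum x_{i,P}P$, where $x_{i,P}\in\{0,1\}$ if $P$ is ramified. Put $x_P=\max_ix_{i,P}$ and
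\[ M=M_{i_0}+\sum x_PP,\qquad A_i=\sum(x_P-x_{i,P})P,\qquad A=\max_iA_i. \]
Then $A$ is primitive, $M_i\equiv M-A_i$ and $\deg A\leqslant\sum\deg D_i$.

The levels of the clusters add up to $m\leqslant k\rho\Delta\leqslant g/8$, and their centres are at distance at least $\Delta-m\geqslant\Delta/2$. The bound of Proposition~\ref{fourier} is $O_q(c_0^gq^{-g/4})$. With Proposition~\ref{hecke} this gives, for large $q$,
\[ \prod_a\widehat V_a(1)=\prod_{i=1}^k\mu(n_i)+o(1). \]
If there is only one cluster we are done. Otherwise apply Proposition~\ref{indep} with $\Delta/2$ in place of $\Delta$. Here
\[ \gamma\geqslant\frac{\Delta}{2\cdot6^kk!}-4k^2\rho\Delta-4k\geqslant\frac{\rho^{k^2}g}{4\cdot6^kk!}-4k. \]
So the error is $O_{q,k}(c_k^gq^{-\delta_kg})$ for some $\delta_k>0$ that depends only on $k$. It tends to $0$ once $q^{\delta_k}>c_k$.
\end{proof}

\end{document}
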